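\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{Newton strata and rational curves in the flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mili\'cevi\'c showed that the maximal Newton point in a superregular affine Schubert cell and the minimal degree in a quantum product of Schubert classes obey the same formula, and asked for the geometric relationship behind this coincidence. We prove that the affine Deligne-Lusztig variety for a superregular $x=t^{v\lambda}w$ and the Newton point $\lambda-d$ is a disjoint union of copies of a variety of rational curves of degree $d$ in $G/B$. These curves join two opposite Schubert cells and leave a big cell at only one point. The key step, which needs no regularity, computes Newton points from the contact orders of an arc with the Schubert divisors. As applications, the lowest degree Gromov-Witten invariants count points on a lift of the affine Deligne-Lusztig variety for the maximal Newton point, and the coefficients of the $J$-function of $G/B$ are weighted sums of equivariant multiplicities of affine Deligne-Lusztig varieties.
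\end{abstract}

\maketitle

\section{Introduction}

This paper identifies two families of varieties. The first consists of affine Deligne-Lusztig varieties, which are defined by the Frobenius automorphism in characteristic $p>0$. The second consists of spaces of rational curves in the flag variety, of the kind which define quantum cohomology. We recall what is known on each side before stating the result.

\subsection{Newton strata}

Let $G$ be a split group over $F=\overline{\F}_q((t))$, with Iwahori subgroup $I$ and Frobenius $\sigma$. Kottwitz \cite{Kot} attached a Newton point $\nu(g)$ to each $g\in G(F)$. The level sets of $\nu$ in a cell $IxI$ are its \emph{Newton strata}, and their geometry is governed by the affine Deligne-Lusztig varieties
\[
X_x(b)=\{yI\in G(F)/I \mid y^{-1}b\sigma(y)\in IxI\}.
\]
For $x=t^{v\lambda}w$ with $\lambda$ dominant and far from the walls, Mili\'cevi\'c \cite{Mil} proved that the largest Newton point in $IxI$ is $\lambda-\wt(u,v)$. Here $u=w^{-1}v$, and $\wt(u,v)$ is the weight of a shortest path from $u$ to $v$ in the quantum Bruhat graph. The hypothesis on $\lambda$ was weakened in \cite{HN,Sad}, and Schremmer \cite{Sch1} found a formula for all $x$.

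\subsection{Rational curves}

The quantum product $\sigma_u*\sigma_{w_0v}$ is defined by counting rational curves in $G/B$ which join two opposite Schubert varieties. By Fulton and Woodward \cite{FW} and Postnikov \cite{Pos}, the smallest degree in this product is again $\wt(u,v)$. The two appearances of this weight were obtained by separate computations. In \cite[Section 1.4]{Mil}, Mili\'cevi\'c asks how quantum cohomology is related to the geometry of the affine flag variety in characteristic $p$, and whether the two sets of degrees have more in common than their extreme elements.

\subsection{Main theorem and applications}

Informally, our answer is as follows. The precise statement is Theorem \ref{T:main}.

\begin{main}
Let $x=t^{v\lambda}w$ and $u=w^{-1}v$. Suppose that $\lambda$ is far from the walls, relative to a degree $d$. Then $X_x(t^{\lambda-d})$ is a disjoint union of copies of the variety of maps $f:\PP^1\to G/B$ of degree $d$ such that
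\[
f(0)\in B^-uB/B,\qquad f(\infty)\in BvB/B,\qquad f(\PP^1\setminus\{0\})\subset vB^-B/B.
\]
\end{main}

In this range the variety $X_x(t^{\lambda-d})$ therefore depends neither on $\lambda$ nor on $\sigma$. If the third condition is dropped, the resulting space of curves is a local model for the Newton stratification of $IxI$ (Proposition \ref{T:model}). In the minimal degree the third condition is automatic, and so the lowest term of the quantum product is computed on the variety attached to the maximal Newton point (Corollary \ref{T:lowest}). In every degree, the coefficient of Givental's $J$-function is a weighted sum of multiplicities of components of an affine Deligne-Lusztig variety (Theorem \ref{T:J}). Newton strata thus determine the equivariant quantum cohomology ring of $G/B$. The Newton points near $\lambda$ correspond exactly to the degrees of the curves in the theorem (Corollary \ref{T:poset}). In general this set of degrees neither contains nor is contained in the set of degrees in the quantum product (Example \ref{E:SL4}).

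The closest earlier work concerns semi-infinite orbits. G\"ortz, Haines, Kottwitz, and Reuman \cite{GHKR1,GHKR2} use these orbits to compute dimensions, and Xiao and Zhu \cite{XZ} match components in the affine Grassmannian with Mirkovi\'c-Vilonen cycles. Under a regularity hypothesis like ours, Schremmer \cite{Sch2} obtains the dimension and the top components of $X_x(b)$ from intersections of opposite semi-infinite orbits. In the affine Grassmannian, such intersections are known to be fibers of spaces of based curves \cite{FM,BFGM}. We owe this point of view to those papers. What we add is a formula for the Newton point of each individual element, an equality of varieties at Iwahori level, the local models, and the consequences for Gromov-Witten theory. Theorem \ref{T:J} also relies on Braverman's description of the $J$-function \cite{Bra}.

\subsection{Future directions}

The isomorphism in the main theorem is limited to regular Newton points, and so it says nothing about the basic locus. Some restriction is necessary; see Section \ref{S:Hyp}. For singular Newton points one would like a description which combines curves in $G/P$ with affine Deligne-Lusztig varieties for the Levi factor. We also do not obtain a positive combinatorial rule for Gromov-Witten invariants.

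\subsection{Overview of the paper}

Section \ref{S:Setup} defines the arcs and curves that we use, and Section \ref{S:Main} states the main theorem and its applications. Section \ref{S:Slopes} relates slopes to contact orders, and Section \ref{S:Parts} passes from arcs to curves. The remaining proofs are in Section \ref{S:Proof}.

\section{Newton Points, Arcs, and Curves}\label{S:Setup}

\subsection{Notation}

Let $G$ be a split, simple, simply connected group of rank $r$ with Coxeter number $h$. Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, and $\rho^\vee$ for the sum of the fundamental coweights. Elements of the Weyl group $W$ are represented in $G(\Z)$. For $d$ in the coroot lattice $Q^\vee$, put $d_i=\langle d,\omega_i\rangle$ and $|d|=\sum d_i$. We write $d\ge0$ if all $d_i\geq 0$.

Let $k$ be an algebraically closed field, and put $F=k((t))$ and $\cO=k[[t]]$. We treat two cases at once.
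\begin{enumerate}
\item $k=\overline{\F}_q$, and $\sigma$ is the Frobenius automorphism acting on coefficients.
\item $k=\overline{\F}_q$ or $k=\C$, and $\sigma$ is the identity.
\end{enumerate}
In the second case $X_x(b)$ is called an affine Lusztig variety. We always give $X_x(b)$ its reduced structure. Let $K=G(\cO)$, let $K_1$ be the kernel of $K\to G(k)$, and let $I\subset K$ be the preimage of $B^-$. We write an element of the affine Weyl group as
\[
x=t^{v\lambda}w=v\,t^\lambda u^{-1},\qquad u=w^{-1}v,
\]
with $\lambda$ dominant, and we put $m_i=\langle\lambda,\alpha_i\rangle$.

Let $V_i$ be the Weyl module of highest weight $\omega_i$, with highest weight vector $e_i$. Let $\xi_i\in V_i^*$ be the lowest weight vector with $\langle\xi_i,e_i\rangle=1$. The \emph{principal minors} are $\Delta_i(\gamma)=\langle\xi_i,\gamma e_i\rangle$. They are invariant under $U^-$ on the left and $U$ on the right, and the big cell $U^-B$ is the locus where none of them vanishes. Since $(G/B)(F)=(G/B)(\cO)$, it follows that
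\begin{equation}\label{E:integral}
n\in U^-(F)\text{ lies in }U^-(\cO)\iff ne_i\in V_i\otimes\cO\text{ for all }i.
\end{equation}
The same holds for $U$ and the vectors $\xi_i$.

\subsection{Newton points}

The Newton point $\nu(g)$ is the dominant rational coweight with the following property. For each representation $V$, the slopes of $g\sigma$ on $V\otimes F$ are the numbers $\langle\nu(g),\chi\rangle$, where $\chi$ runs over the weights of $V$. When $\sigma$ is the identity, slopes are valuations of eigenvalues. In particular, the smallest slope on $V_i^*\otimes F$ is $-\langle\nu(g),\omega_i\rangle$. We put $\mathcal N(G)_x=\{\nu(g)\mid g\in IxI\}$.

\subsection{Arcs}

Define the cells
\[
C^u=B^-uB/B,\qquad C_v=BvB/B,\qquad \Omega_v=vU^-B/B.
\]
Then $C_v\subset\Omega_v$. The complement of $\Omega_v$ is the union of the divisors $D_i^v=\{gB\mid\Delta_i(v^{-1}g)=0\}$.

An \emph{arc} is a point $a\in(G/B)(\cO)$, and its \emph{center} is its reduction modulo $t$. The arcs centered on $C^u$ form the single orbit $IuB$. If $a=gB$ with $g\in K$, then the \emph{contact order} of $a$ with $D_i^v$ is
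\[
\ord_i^v(a)=\val\Delta_i(v^{-1}g)\in\Z_{\ge0}\cup\{\infty\}.
\]
We say that $a$ has \emph{contact $d$} if $\ord_i^v(a)=d_i$ for all $i$.

\begin{defn}\label{D:arc}
Given $g\in IxI$, choose a factorization $g=i_1xi_2$ with $i_1,i_2\in I$. The \emph{arc of $g$} is $a(g)=(i_2\sigma(i_1))^{-1}uB$.
\end{defn}

This arc depends on the factorization. It is centered on $C^u$, and every arc centered on $C^u$ arises in this way. If $\gamma=v^{-1}(i_2\sigma(i_1))^{-1}u$, then
\begin{equation}\label{E:normal}
(i_1v)^{-1}g\,\sigma(i_1v)=t^\lambda\gamma^{-1},\qquad a(g)=v\gamma B,\qquad \ord^v_i a(g)=\val\Delta_i(\gamma).
\end{equation}

\subsection{Curves of maximal contact}\label{S:curves}

We use $t$ as the coordinate on $\PP^1$. A map $f:\PP^1\to G/B$ has degree $d$ if its intersection number with each $D_i^v$ is $d_i$. Define
\[
M_d(u,v)=\{f:\PP^1\to G/B\text{ of degree }d\mid f(0)\in C^u,\ f(\infty)\in C_v\}.
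\]
This scheme is defined over $\Z$. The space of all maps of degree $d$ is smooth, and evaluation at $0$ and $\infty$ is transverse to $C^u\times C_v$ because $\mathfrak b+\mathfrak b^-=\mathfrak g$. Hence $M_d(u,v)$ is smooth over $\Z$, of relative dimension $2|d|+\ell(v)-\ell(u)$.

For $f\in M_d(u,v)$, the divisor $f^*D_i^v$ lies in $\A^1$, and so it is given by a monic polynomial of degree $d_i$. The lower coefficients of these polynomials define a morphism $\pi:M_d(u,v)\to\A^{|d|}$.

\begin{defn}
The variety of \emph{curves of maximal contact} is the reduced fiber
\[
A_d(u,v)=\pi^{-1}(0)=\{f\in M_d(u,v)\mid f(\PP^1\setminus\{0\})\subset\Omega_v\}.
\]
\end{defn}

Each $f\in A_d(u,v)$ is uniquely of the form $f=vnB$, where $n\in U^-(k[t^{-1}])$ and $n(\infty)\in v^{-1}Uv$. Put
\[
\iota(f)=(vn)^{-1}I\in G(F)/I .
\]
The elements $n$ satisfying these two conditions are the usual coordinates on the semi-infinite orbit $U^-(F)v^{-1}I/I$. Thus $\iota$ is a locally closed embedding.

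We also need based versions. Let $M_d$ be the space of maps of degree $d$ with $f(\infty)=B$, with no condition at $0$. Let $A_d\subset M_d$ be the reduced fiber $\pi^{-1}(0)$, formed with $v=1$. For $f=nB\in A_d$, put $\iota(f)=n^{-1}K\in G(F)/K$.

\section{The Main Theorem and Applications}\label{S:Main}

\subsection{Statement of the main theorem}

\begin{theorem}\label{T:main}
Let $x=t^{v\lambda}w$ with $\lambda$ dominant. Put $u=w^{-1}v$ and $m_i=\langle\lambda,\alpha_i\rangle$.
\begin{enumerate}
\item For every $g\in IxI$ and every $i$,
\[
\min\Big\{\langle\lambda-\nu(g),\omega_i\rangle,\ \frac{m_i}{2}\Big\}=\min\Big\{\ord_i^v a(g),\ \frac{m_i}{2}\Big\}.
\]
\item Let $d\ge0$, and suppose that $m_i>(h+1)\max_j d_j$ for all $i$. Then
\[
X_x(t^{\lambda-d})=\bigsqcup_{\mu\in Q^\vee}t^\mu\,\iota\big(A_d(u,v)\big),
\]
and each piece on the right is open and closed.
\end{enumerate}
\end{theorem}

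The right side of (2) does not involve $\sigma$. He has related the dimensions and the components of affine Deligne-Lusztig varieties to those of affine Lusztig varieties in general \cite{He1,He2}. In the present range the two varieties are equal.

The theorem also describes $X_\lambda(b)=\{yK\mid y^{-1}b\sigma(y)\in Kt^\lambda K\}$.

\begin{cor}\label{T:Gr}
Under the hypothesis of Theorem \ref{T:main}(2), we have $X_\lambda(t^{\lambda-d})=\bigsqcup_{\mu\in Q^\vee} t^\mu\iota(A_d)$.
\end{cor}

\begin{proof}
The variety $X_\lambda(b)$ is the union of the images of the $X_x(b)$ for $x=vt^\lambda u^{-1}$ with $u,v\in W$. If $f=vnB\in A_d(u,v)$, then $n(\infty)^{-1}nB$ lies in $A_d$, and both curves have the same image $n^{-1}K$. All of $A_d$ arises in this way, since $A_d=\bigsqcup_uA_d(u,1)$. The pieces are disjoint because they lie in different $U^-(F)$-orbits.
\end{proof}

\subsection{The poset of Newton points}

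Part (1) of the theorem treats each simple root separately. It therefore applies to singular $\lambda$ and to nonintegral Newton points. For $S\subset\{1,\dots,r\}$, let $P\supset B$ be the parabolic subgroup whose Levi factor has the simple roots $\alpha_i$ with $i\notin S$. The degree of a curve in $G/P$ is a tuple $(d_i)_{i\in S}$.

\begin{cor}\label{T:poset}
Let $(d_i)_{i\in S}$ be integers with $0\leq 2d_i<m_i$. The following are equivalent.
\begin{enumerate}
\item Some $\nu\in\mathcal N(G)_x$ satisfies $\langle\lambda-\nu,\omega_i\rangle=d_i$ for all $i\in S$.
\item There is a map $f:\PP^1\to G/P$ of degree $(d_i)_{i\in S}$ with $f(0)\in B^-uP/P$, $f(\infty)\in BvP/P$, and $f(\PP^1\setminus\{0\})\subset vB^-P/P$.
\end{enumerate}
In particular, if $2d_i<m_i$ for all $i$, then $\lambda-d\in\mathcal N(G)_x$ if and only if $A_d(u,v)\neq\emptyset$.
\end{cor}

\begin{proof}
By Theorem \ref{T:main}(1), the first statement says that some arc in $G/P$ centered on $B^-uP/P$ has contact orders $(d_i)_{i\in S}$. The germ at $0$ of a map as in (2) is such an arc. Conversely, the principal part of such an arc is a map as in (2); see Section \ref{S:principal}.
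\end{proof}

\subsection{Connections to quantum Schubert calculus}

Let $\sigma_z$ be the class of the closure of $C^z$. We use the two theorems quoted in the introduction. For the Frobenius automorphism and all $m_i$ large, the maximum of $\mathcal N(G)_x$ is $\lambda-\wt(u,v)$ \cite{Mil}. Over $\C$, the weight $\wt(u,v)$ is the smallest degree in $\sigma_u*\sigma_{w_0v}$, and every rational curve joining the closures of $C^u$ and $C_v$ has degree at least $\wt(u,v)$ \cite{FW,Pos}.

\begin{cor}\label{T:lowest}
Let $d=\wt(u,v)$, and assume the hypothesis of Theorem \ref{T:main}(2). Then $X_x(t^{\lambda-d})$ is a disjoint union of copies of the fiber over $k$ of the smooth $\Z$-scheme $M_d(u,v)$. If $\ell(z)=2|d|+\ell(v)-\ell(u)$, then the Gromov-Witten invariant $\langle\sigma_u,\sigma_{w_0v},\sigma_z\rangle_d$ is the number of complex points $f$ of this scheme for which $f(1)$ lies in a fixed general translate of $C^z$.
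\end{cor}

\begin{proof}
Let $f\in M_d(u,v)$, and let $d'\le d$ be the contact of its germ at $0$. The principal part of this germ lies in $A_{d'}(u,v)$. If $k=\C$, then $d'\ge d$ by the second theorem quoted above. If $k=\overline\F_q$, then $d'\geq d$ by the first theorem and Corollary \ref{T:poset}, applied with a large $\lambda$. Thus $M_d(u,v)=A_d(u,v)$, and Theorem \ref{T:main}(2) gives the first claim. The second claim is the enumerative meaning of the Gromov-Witten invariants of a homogeneous space \cite{FW}.
\end{proof}

In higher degrees, the curves of maximal contact form only one fiber of $\pi$, and the two sets of degrees separate.

\begin{example}\label{E:SL4}
Let $x=t^\lambda w_0$ with all $m_i$ large, so that $u=w_0$ and $v=1$. For $G=SL_2$, the variety $A_d(u,v)$ is nonempty for all $d>0$, whereas $\sigma_{w_0}*\sigma_{w_0}=q_1$.

For $G=SL_4$, the quantum Giambelli and Monk formulas of \cite{FGP} give
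\[
\sigma_{w_0}*\sigma_{w_0}=q_1q_2^2q_3\big(\sigma_{4132}+\sigma_{3241}+q_1\sigma_{1342}+q_3\sigma_{3124}+q_1q_3\big),
\]
so that the degree $(1,2,2)$ occurs. An arc centered at $w_0B$ has the form $yw_0B$ with $y\in I$. Up to sign, its minors $\Delta_1$ and $\Delta_3$ are the upper right entries of $y$ and $y^{-1}$. Write $y\equiv b(1+tY)$ modulo $t^2$, with $b$ lower triangular. These two entries are then congruent to $tb_{11}Y_{14}$ and $-tY_{14}b_{44}^{-1}$. Hence $\ord_1=1$ if and only if $\ord_3=1$, and the degree $(1,2,2)$ does not give a Newton point.
\end{example}

\subsection{Descendant invariants}

The $T$-equivariant $J$-function of the complex flag variety, restricted to the base point, is $1+\sum_{d>0}J_d\,q^d$, where
\[
J_d=\int_{\overline{M}_{0,1}(G/B,d)}\frac{\mathrm{ev}^*[\mathrm{pt}]}{\hbar(\hbar-\psi)}.
\]
This series determines the equivariant quantum cohomology ring with rational coefficients, whose relations are the symbols of the differential equations satisfied by the $J$-function \cite{Giv,Kim}.

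By Corollary \ref{T:Gr}, the variety $X_\lambda(t^{\lambda-d})$ consists of the translates of $\iota(A_d)$. We attach two invariants to each irreducible component $Z$ of $A_d$.

First, by \eqref{E:normal} and Theorem \ref{T:main}(1), the closed Newton stratum $\{\nu\le\lambda-d\}$ in $Kt^\lambda K$ is defined by the $|d|$ equations
\begin{equation}\label{E:jets}
\Delta_i(\gamma)\equiv0\pmod{t^{d_i}},\qquad i=1,\dots,r.
\end{equation}
For $N>\max_i d_i$, these equations define a subscheme of the space of jets $(G/B)(\cO/t^N)$. We will see that $U^-(\cO)\cdot Z$ is dense in a component of this subscheme. Let $m_Z$ be the multiplicity of that component.

Second, let $\mathbb G_m$ act by loop rotation, with weight $\hbar$ on the tangent line to $\PP^1$ at $0$. The torus $T\times\mathbb G_m$ preserves the closure of $\iota(Z)$ in $G(F)/K$, and the base point is an attractive fixed point of this closure. Let $e(Z)$ be the equivariant multiplicity at that point \cite{Bri}. Recall that at a smooth point this is the inverse of the product of the tangent weights.

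\begin{theorem}\label{T:J}
For every $d>0$, and for $k$ of any characteristic,
\[
J_d=\frac{1}{\hbar^{|d|}\,d_1!\cdots d_r!}\sum_Z m_Z\,e(Z).
\]
\end{theorem}

\begin{example}
For $G=SL_2$, there is one component. Near the base point its closure is an affine space with weights $j\hbar-\alpha$ for $1\le j\le d$. We recover $J_d=1/\prod_{j=1}^d j\hbar(j\hbar-\alpha)$.

For $G=SL_3$ and $d=\alpha_1^\vee+\alpha_2^\vee$, there are two components, each with $m_Z=1$. They give
\[
J_d=\frac1{\hbar^2(\hbar-\alpha_1-\alpha_2)}\Big(\frac1{\hbar-\alpha_1}+\frac1{\hbar-\alpha_2}\Big).
\]
\end{example}

\section{Slopes and Contact Orders}\label{S:Slopes}

The first part of the main theorem reduces to a lemma in linear algebra. Its proof is the successive approximation familiar from the canonical subgroup and the slope filtration \cite{Katz1,Katz2}.

\begin{lemma}\label{T:slope}
Let $\tau=\sigma^{\pm1}$ and $m\ge0$. Let $L=\cO\xi\oplus L'$ be a free $\cO$-module of finite rank. Consider a block matrix
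\[
A=\begin{pmatrix}a&\beta\\ t^mc&t^mD\end{pmatrix}
\]
which is invertible over $F$, where $a,\beta,c,D$ have entries in $\cO$. Let $s$ be the smallest slope of $A\tau$, and let $j=\val a$. Then $\min\{s,m/2\}=\min\{j,m/2\}$.

If $j<m/2$, then $A\tau$ has exactly one stable line of slope $s$. This line is spanned by a vector in $\xi+t^{j+1}L'$.
\end{lemma}

\begin{proof}
Suppose first that $j\ge m/2$. For $z\in F$ and $y\in L'\otimes F$, put $\val'(z\xi+y)=\min\{\val z,\val y-m/2\}$. The operator $A\tau$ raises $\val'$ by at least $m/2$. Therefore $s\ge m/2$.

Now suppose that $j<m/2$, and let $y\in t^{j+1}L'$. The line through $\xi+y$ is stable if and only if $y$ is a fixed point of
\[
\varphi(y)=\frac{t^m(c+D\tau(y))}{a+\beta\tau(y)}.
\]
The denominator has valuation $j$. Hence $\varphi(y)\in t^{m-j}L'\subset t^{j+1}L'$, and
\[
\val(\varphi(y)-\varphi(y'))\ge m-2j+\val(y-y').
\]
Thus $\varphi$ is a contraction and has a fixed point $y$. The corresponding line has slope $\val(a+\beta\tau(y))=j$. The operator induced on the quotient by this line has matrix $t^mD-y\beta$, which is divisible by $t^{j+1}$. All other slopes are therefore greater than $j$. It follows that $s=j$ and that the line is unique.
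\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
By \eqref{E:normal}, we may replace $g$ by $t^\lambda\gamma^{-1}$. Let $L=V_i^*\otimes\cO$ and $\xi=\xi_i$, and let $L'$ be spanned by the remaining weight spaces. The weights in $L'$ are at least $-\omega_i+\alpha_i$, and $\lambda$ is dominant. Hence $A=t^{\langle\lambda,\omega_i\rangle}\,t^\lambda\gamma^{-1}$ has the form in Lemma \ref{T:slope}, with $m=m_i$ and
\[
a=\langle\gamma^{-1}\xi_i,e_i\rangle=\Delta_i(\gamma).
\]
The smallest slope of $A\sigma$ is $\langle\lambda-\nu(g),\omega_i\rangle$, and so the lemma gives the result.
\end{proof}

\section{Principal Parts and Local Models}\label{S:Parts}

\subsection{Principal parts}\label{S:principal}

Let $P\supset B$ be a parabolic subgroup, and let $R$ be the unipotent radical of the opposite parabolic. Put $H=R(F)\cap v^{-1}Iv$. Let $\mathcal R$ be the group of those $n\in R(k(t))$ which are regular at $\infty$ and satisfy $n(\infty)\in v^{-1}Uv$. The maps $f:\PP^1\to G/P$ with $f(\infty)\in BvP/P$ are exactly the maps $vnP$ with $n\in\mathcal R$. For $z\in k^\times$, write $\cO_z\subset F_z$ for the completed local ring at $z$ and its field of fractions.

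\begin{lemma}\label{T:partial}
Taking cosets gives a bijection
\[
\mathcal R\longrightarrow H\backslash R(F)\times\sideset{}{'}\prod_{z\in k^\times}R(\cO_z)\backslash R(F_z),
\]
where almost all coordinates in the restricted product are trivial.
\end{lemma}

\begin{proof}
The group $R$ has a central series whose quotients are root subgroups. Each subgroup in the statement is the product of its intersections with the root subgroups. By induction it suffices to treat a single root $\alpha$.

If $v\alpha<0$, then $H$ becomes $\cO$, and $\mathcal R$ becomes the group of rational functions vanishing at $\infty$. If $v\alpha>0$, then $H$ becomes $t\cO$, and $\mathcal R$ becomes the group of rational functions regular at $\infty$. In both cases the claim is the partial fraction expansion.
\end{proof}

An arc in $G/P$ with finite contact orders has the form $vn'P$ with $n'\in R(F)$. By the lemma, the coset $Hn'$ contains a unique $n\in\mathcal R$ with no pole outside $0$. We call the curve $f=vnP$ the \emph{principal part} of the arc. The group $vHv^{-1}$ lies in both $I$ and $vU^-(\cO)v^{-1}$. Therefore the arc and the germ of $f$ at $0$ are centered on the same $B^-$-orbit and have the same contact orders. Since $f$ meets the divisors only at $0$, these contact orders form the degree of $f$.

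For $P=B$, Lemma \ref{T:partial} also describes the other fibers of $\pi$, as in the factorization property of \cite{FM}. The curves in $M_d(u,v)$ having contact $d^z$ at each $z\in k$ are in bijection with
\[
A_{d^0}(u,v)\times\prod_{z\ne0}A_{d^z}.
\]
In view of the main theorem, every fiber of $\pi$ is thus in bijection with a product of pieces of affine Deligne-Lusztig varieties.

\subsection{Local models}

Now take $P=B$, and fix $N>\max_i d_i$. Let $Y=(G/B)(\cO/t^N)$ be the variety of jets, and let $Y^u\subset Y$ consist of the jets centered on $C^u$. Let $H_N$ be the image of $vHv^{-1}$ modulo $t^N$.

\begin{prop}\label{T:model}
Acting on the jet of a curve at $0$ gives morphisms
\[
U^-(\cO/t^N)\times M_d\longrightarrow Y\qquad\text{and}\qquad H_N\times M_d(u,v)\longrightarrow Y^u.
\]
Each is smooth at every point whose second coordinate is a curve of maximal contact. The image of $H_N\times A_d(u,v)$ is the set of jets in $Y^u$ with contact $d$.
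\end{prop}

\begin{proof}
Let $f\in A_d$, and let $\mathcal T$ be the pullback under $f$ of the tangent bundle of $G/B$. Since $\mathcal T$ is globally generated, $M_d$ is smooth at $f$, with tangent space $H^0(\mathcal T(-\infty))$. The action of $U^-$ gives a map $\mathfrak u^-\otimes\cO_{\PP^1}\to\mathcal T$, which is an isomorphism away from $0$. Its cokernel $Q$ is therefore a torsion sheaf supported at $0$. The bundle $\mathfrak u^-\otimes\cO_{\PP^1}(-\infty)$ has no cohomology, and so $H^0(\mathcal T(-\infty))\to Q$ is bijective. Hence $\mathfrak u^-\otimes\cO$ and $H^0(\mathcal T(-\infty))$ together span the completed stalk of $\mathcal T$ at $0$. The first morphism thus has surjective differential at $(1,f)$, and equivariance gives smoothness at every $(y,f)$.

Now translate by $v$. The space of maps of degree $d$ with $f(\infty)\in C_v$ is $(U\cap vU^-v^{-1})\times vM_d$, and multiplication gives an isomorphism
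\[
H_N\times(U\cap vU^-v^{-1})\cong vU^-(\cO/t^N)v^{-1}.
\]
Since $H_N$ preserves $Y^u$, the second morphism is the base change to $Y^u$ of the translate of the first. The last claim follows by taking principal parts.
\end{proof}

The map $I\times I\to Y^u$ of Definition \ref{D:arc} is also smooth and surjective modulo $t^N$, since this already holds in the variable $i_2$. Suppose that $2d_i<m_i$ for all $i$, and let $0\le d'\le d$. By Theorem \ref{T:main}(1), the preimage in $I\times I$ of the Newton stratum for $\lambda-d'$ equals the preimage of the set of jets with contact $d'$. Near the stratum for $\lambda-d$, the Newton stratification of $IxI$ is therefore smoothly equivalent to the stratification of $M_d(u,v)$ by contact at $0$.

\section{Affine Deligne-Lusztig Varieties Parametrize Curves}\label{S:Proof}

Until the end of Section \ref{S:MainPf}, put $D=\max_j d_j$ and $\nu=\lambda-d$, and assume that $m_i>(h+1)D$ for all $i$. Since $\langle d,\alpha_i\rangle\le2D$, we have
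\begin{equation}\label{E:depth}
\langle\nu,\alpha_i\rangle>(h-1)D\qquad\text{and}\qquad m_i>2d_i .
\end{equation}
In particular, $\nu$ is dominant and regular.

\subsection{From curves to points}

\begin{prop}\label{T:in}
If $f\in A_d(u,v)$, then $\iota(f)\in X_x(t^\nu)$. Moreover, $\iota(f)\in U(F)t^du^{-1}I/I$.
\end{prop}

\begin{proof}
Write $f=vnB$. The germ of $f$ at $0$ lies in $IuB$. After absorbing an element of $T(\cO)$, we can therefore write
\begin{equation}\label{E:factor}
n=\gamma\,n_1t^{-d},\qquad\gamma\in v^{-1}Iu,\quad n_1\in U(F).
\end{equation}
The exponent is $-d$ because $\Delta_i(n)=1$ and $\val\Delta_i(\gamma)=d_i$. This proves the second claim.

We next bound the poles of $n$ and $n_1$. From \eqref{E:factor} we obtain
\[
ne_i=t^{-d_i}\gamma e_i\qquad\text{and}\qquad n_1\xi_i=t^{-d_i}\gamma^{-1}\xi_i .
\]
These vectors have poles of order at most $D$. Put $\delta=D\rho^\vee$, which acts on $G$ by conjugation. Replacing $n$ by $t^{-\delta}nt^\delta$ multiplies each component of $ne_i$ other than $e_i$ by a positive power of $t^D$. The same applies to $n_1$, with $\delta$ replaced by $-\delta$. By \eqref{E:integral},
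\[
n_0:=t^{-\delta}nt^\delta\in U^-(\cO)\qquad\text{and}\qquad t^\delta n_1t^{-\delta}\in U(\cO).
\]

Using \eqref{E:factor}, we now factor
\[
n\,t^\nu\sigma(n)^{-1}=\eta_1\cdot t^\lambda\sigma(\gamma)^{-1}\cdot\eta_2,
\]
where
\[
\eta_1=t^\lambda\sigma(n_1)^{-1}t^{-\lambda},\qquad
\eta_2=\sigma(n)\,t^{-\nu}nt^\nu\,\sigma(n)^{-1}=t^\delta\big(\sigma(n_0)\,t^{-\nu}n_0t^\nu\,\sigma(n_0)^{-1}\big)t^{-\delta}.
\]
Since $\lambda-\delta$ is dominant and regular, $\eta_1\in K_1$. By \eqref{E:depth}, the element of $U^-(\cO)$ in parentheses is congruent to $1$ modulo $t^{(h-1)D+1}$. Every root has height at most $h-1$, and so conjugation by $t^\delta$ lowers the valuation of each root coordinate by at most $(h-1)D$. Thus $\eta_2\in K_1$ as well. Therefore
\[
(vn)\,t^\nu\sigma(vn)^{-1}\in K_1\,v\,t^\lambda\,(u^{-1}Iv)\,v^{-1}K_1\subset IxI,
\]
which says that $\iota(f)\in X_x(t^\nu)$.
\end{proof}

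\subsection{From points to curves}

For the converse, we locate the two opposite flags which are preserved by Frobenius.

\begin{prop}\label{T:out}
Every point of $X_x(t^\nu)$ has the form $t^\mu\iota(f)$, with $\mu\in Q^\vee$ and $f\in A_d(u,v)$.
\end{prop}

\begin{proof}
Suppose that $y^{-1}t^\nu\sigma(y)=i_1xi_2$, and put $z=yi_1v$. By \eqref{E:normal},
\begin{equation}\label{E:z}
yI=zv^{-1}I,\qquad z^{-1}t^\nu\sigma(z)=t^\lambda\gamma^{-1},\qquad\gamma\in v^{-1}Iu .
\end{equation}
Since $2d_i<m_i$, Theorem \ref{T:main}(1) gives $\val\Delta_i(\gamma)=d_i$. Let
\[
\Phi=t^\lambda\gamma^{-1}\sigma=z^{-1}(t^\nu\sigma)z .
\]

The line through $z^{-1}\xi_i$ in $V_i^*\otimes F$ is $\Phi$-stable and has the smallest slope. By Lemma \ref{T:slope}, it is spanned by a vector congruent to $\xi_i$ modulo $t^{d_i+1}$. Since this holds for every $i$, we obtain
\begin{equation}\label{E:eps}
z^{-1}\in\varepsilon B^-(F),\qquad\varepsilon\in U(\cO)\cap K_1,\qquad\varepsilon\xi_i\equiv\xi_i\pmod{t^{d_i+1}} .
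\end{equation}

Next consider the $\sigma^{-1}$-linear operator $t^{-\lambda}\Phi^{-1}t^\lambda=t^{-\lambda}\sigma^{-1}(\gamma)\,\sigma^{-1}$ on $V_i\otimes F$. The line through $t^{-\lambda}z^{-1}e_i$ is stable under this operator and has the smallest slope. After scaling by $t^{\langle\lambda,\omega_i\rangle}$, Lemma \ref{T:slope} applies with $\xi=e_i$, $m=m_i$, and $a=\sigma^{-1}(\Delta_i(\gamma))$. Hence
\begin{equation}\label{E:eps2}
t^{-\lambda}z^{-1}\in\varepsilon'B(F),\qquad\varepsilon'\in U^-(\cO)\cap K_1,\qquad\varepsilon'e_i\equiv e_i\pmod{t^{d_i+1}} .
\end{equation}

Using \eqref{E:eps}, write $z^{-1}=\varepsilon ns$ with $n\in U^-(F)$ and $s\in T(F)$. By \eqref{E:z} we have $\sigma(z)^{-1}=\gamma t^{-\lambda}z^{-1}t^\nu$, which lies in $\gamma\varepsilon'B(F)$ by \eqref{E:eps2}. Therefore
\[
\sigma(n)B=\gamma'B,\qquad\text{where }\gamma'=\sigma(\varepsilon)^{-1}\gamma\varepsilon'\in K .
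\]
The elements $\gamma'$ and $\gamma$ agree modulo $t$, and
\[
\Delta_i(\gamma')=\langle\sigma(\varepsilon)\xi_i,\gamma\varepsilon'e_i\rangle\equiv\Delta_i(\gamma)\pmod{t^{d_i+1}}.
\]
Thus the arc $v\sigma(n)B$ is centered on $C^u$ and has contact $d$. Both properties are preserved by $\sigma^{-1}$, and so they hold for the arc $vnB$.

Finally, $yI=s^{-1}(vn)^{-1}I$ because $\varepsilon\in K_1$. Write $s^{-1}=t^\mu s_0$ with $s_0\in T(\cO)$. The arc $vs_0ns_0^{-1}B$ is also centered on $C^u$ and has contact $d$. Its principal part $f$ lies in $A_d(u,v)$, and $yI=t^\mu\iota(f)$.
\end{proof}

\subsection{Proof of the main theorem}\label{S:MainPf}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Each $t^\mu$ commutes with $t^\nu\sigma$, and so it preserves $X_x(t^\nu)$. Propositions \ref{T:in} and \ref{T:out} then show that the pieces $t^\mu\iota(A_d(u,v))$ lie in $X_x(t^\nu)$ and cover it.

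The image in $G(F)/K$ of the piece indexed by $\mu$ lies in
\[
U^-(F)t^\mu K/K\ \cap\ U(F)t^{\mu+d}K/K .
\]
In particular, the pieces are disjoint. The closure of $U^-(F)t^\mu K/K$ meets only the $U^-(F)$-orbits indexed by $\mu'\ge\mu$. The closure of $U(F)t^{\mu+d}K/K$ meets only the $U(F)$-orbits indexed by $\mu'+d$ with $\mu'\le\mu$; see \cite{MV}. Hence each piece is closed in $X_x(t^\nu)$. Every affine Schubert variety meets only finitely many pieces, and so each piece is also open.
\end{proof}

\subsection{Proof of the multiplicity formula}

\begin{proof}[Proof of Theorem \ref{T:J}]
A based curve of degree $d$ is given by polynomials $p_i(t)\in V_i[t]$ with leading terms $t^{d_i}e_i$, which satisfy the Pl\"ucker relations and vanish nowhere. Let $\overline M_d$ be the closure of $M_d$ in the affine space of all tuples with these leading terms. This is the zastava space of \cite{FM}. It has dimension $2|d|$, and loop rotation contracts it to the point $(t^{d_i}e_i)_i$. Over $\C$, Braverman \cite{Bra} proved that the equivariant multiplicity at this point is
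\begin{equation}\label{E:Bra}
e(\overline M_d)=J_d .
\end{equation}

We first check that \eqref{E:Bra} holds in characteristic $p$. Take the closure of $M_d$ over $\Z$, which is flat. Removing the common zeros of the coordinates of each $p_i$ shows that the boundary of a geometric fiber is covered by the images of $M_{d'}\times\A^{|d-d'|}$ for $d'<d$. These have dimension less than $2|d|$. Since $M_d$ is smooth over $\Z$, the fundamental cycle of each fiber is that of the closure of $M_d$. Equivariant multiplicities are constant in flat families of cones, and so \eqref{E:Bra} holds over $k$.

The map $\pi$ extends to $\overline M_d$, where it records the lower coefficients of the monic polynomials $\langle\xi_i,p_i\rangle$. Its reduced zero fiber is $\bigsqcup_{d'\le d}A_{d'}$, embedded by $nB\mapsto(t^{d_i}ne_i)_i$. The variety $A_{d'}$ is the intersection of $U^-(F)K/K$ with $U(F)t^{d'}K/K$, which has dimension $|d'|$; see \cite{BFGM,MV}. The zero fiber is defined by $|d|$ equations, and so its components have dimension at least $|d|$. They are therefore exactly the closures $\overline Z$ of the components $Z$ of $A_d$. The map $n\mapsto n^{-1}K$ identifies $\overline Z$ equivariantly with a neighborhood of the base point in the closure of $\iota(Z)$. Thus $e(\overline Z)=e(Z)$.

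The first morphism of Proposition \ref{T:model} pulls back the scheme \eqref{E:jets} to the product of $U^-(\cO/t^N)$ with the scheme-theoretic zero fiber of $\pi$ in $M_d$. This morphism is smooth along that product. Hence $U^-(\cO)\cdot Z$ is dense in a component of the scheme \eqref{E:jets}, and $Z$ has multiplicity $m_Z$ in the zero fiber of $\pi$.

The generic point of $Z$ lies in the smooth variety $M_d$, and so $m_Z$ is also its intersection multiplicity in the $|d|$ divisors defined by the coordinates of $\pi$. The torus acts on the target of $\pi$ with weights $\hbar,2\hbar,\dots,d_i\hbar$ for each $i$. In the equivariant Chow group of $\overline M_d$, we therefore have
\[
\sum_Zm_Z[\overline Z]=\Big(\prod_i d_i!\,\hbar^{d_i}\Big)[\overline M_d].
\]
Taking equivariant multiplicities and applying \eqref{E:Bra} completes the proof.
\end{proof}

\subsection{Remarks on superregularity}\label{S:Hyp}

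Theorem \ref{T:main}(1) has no regularity hypothesis, and its proof works unchanged over the completed maximal unramified extension of a $p$-adic field. The cutoff $m_i/2$ cannot be raised in general. Indeed, for $G=SL_2$ the number $\langle\lambda-\nu(g),\omega_1\rangle$ never exceeds $m_1/2$, whereas the contact order can be arbitrarily large.

Proposition \ref{T:out} uses the hypothesis on $\lambda$ only through the dominance of $\nu$ and the inequalities $m_i>2d_i$. The factor $h+1$ enters through the bounds on poles in Proposition \ref{T:in}, and we have not tried to optimize it. Some hypothesis is needed in Theorem \ref{T:main}(2). For $G=SL_2$ and the simple reflection $s$, the variety $X_s(1)$ is a disjoint union of copies of $\PP^1\setminus\PP^1(\F_q)$. This variety depends on $q$, and so no description independent of $\sigma$ can apply to it.

\end{document}
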